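\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,lmodern}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=2.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\aff}{\mathfrak a}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\mm}{\mathsf m}
\newcommand{\de}{\mathrm d}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\abn}{\mathrm{Abn}}
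\newcommand{\spn}{\mathrm{span}}
\newcommand{\fl}[1]{\langle #1\rangle}

\begin{document}

\title[Failure of the Sard property in rank $3$ metabelian groups]{Failure of the Sard property for rank 3 polarizations\\ in metabelian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the free-metabelian Carnot group of rank $3$ and sufficiently large even step, the critical values of the end-point map contain an open set of full measure. The same holds in every higher rank. Since the Sard property is known for metabelian groups of rank $2$, this determines exactly the ranks in which all metabelian Lie groups have the Sard property. The proof rests on a family of polynomial magnetic fields on $\R^3$ with infinitely many short spiralling saddle connections, for which we determine the fluxes of all closed characteristic curves.
\end{abstract}
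\maketitle
\tableofcontents

\section{Introduction}

A \emph{polarized group} is a pair $(G,V)$, where $G$ is a connected Lie group and $V$ is a subspace generating its Lie algebra. The \emph{rank} of $(G,V)$ is $\dim(V)$. Each control $u\in L^1([0,1],V)$ determines a curve $\gamma_u$ through the equations $\gamma_u(0)=e$ and $\dot\gamma_u=\de L_{\gamma_u}u$, and hence there is an \emph{end-point map}
\[
\End\colon L^1([0,1],V)\to G,\qquad u\mapsto\gamma_u(1).
\]
The curves corresponding to its critical points are called \emph{abnormal}, and its critical values form the \emph{abnormal set} $\abn(G,V)$. The group has the \emph{Sard property} if this set is negligible. The Sard conjecture of sub-Riemannian geometry predicted the analogous property for every bracket-generating distribution, see \cite[Sec.~10.2]{Mon02} and \cite[Prob.~III]{Agr14}.

Lerario, Rizzi, and Tiberio \cite{LRT26} recently disproved the conjecture for smooth distributions, and Wang and Zelenko \cite{WZ26} gave an equiregular counterexample. Both constructions use flat functions. They leave open the real-analytic case and, in particular, the case of Carnot groups. For the latter, the Sard property has been established in step $2$ and in several other classes \cite{AGL15,LMOPV16,BV20,BNV22}, and also after restriction to piecewise analytic controls \cite{LRT24}. Le Donne, Lerario, Nalon, Paddeu, and Rizzi \cite[Theorem~1.1]{LLNPR26} proved it for all polarizations of rank $2$ on \emph{metabelian} Lie groups, that is, on groups with abelian derived subgroup. In that case the abnormal set is $(\dim(G)-3)$-rectifiable.

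Our main result shows that the opposite behaviour occurs as soon as one more generator is allowed. Denote by $(M_{q,s},V)$ the free-metabelian Carnot group of rank $q$ and step $s$.

\begin{theorem}\label{thm:main}
Let $q\ge3$ and let $s\ge 12q+14$ be even. Then $\abn(M_{q,s},V)$ contains an open subset of $M_{q,s}$ whose complement has zero measure. In particular, almost every point of the rank $3$ Carnot group $M_{3,50}$ is a critical value of the end-point map.
\end{theorem}

Thus the Sard conjecture fails for Carnot groups, and so for real-analytic distributions. Together with \cite[Theorem~1.1]{LLNPR26}, we obtain the exact threshold in the metabelian class.

\begin{corollary}
Let $q\ge2$. All metabelian polarized groups of rank $q$ have the Sard property if and only if $q=2$.
\end{corollary}

The proof takes place in the abelianization $\R^q$. Let $\W_q$ be the space of closed $2$-forms on $\R^q$ whose coefficients are polynomials of degree at most $N\coloneqq s-2$. The \emph{flux} of a rectifiable loop $b$ is the functional $\fl b\in\W_q^*$ given by $\fl b(\de A)=\int_bA$. It records the end-point of the horizontal lift of $b$. This lift is abnormal whenever $b$ is \emph{characteristic} for a non-zero $\omega\in\W_q$, meaning that $\iota_{\dot b}\,\omega=0$ almost everywhere. By Cartan's formula, the flux of a characteristic loop annihilates the Lie derivative $\LL_X\omega=\de\iota_X\omega$ along every affine vector field $X$. The main step of the paper is to show that this can be the only restriction.

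\begin{theorem}\label{thm:flux}
For every even $N\ge48$ there is a non-zero $\omega\in\W_3$ with the following property. A functional $h\in\W_3^*$ is the flux of a characteristic loop of $\omega$ based at the origin if and only if $h(\LL_X\omega)=0$ for every affine vector field $X$ on $\R^3$.
\end{theorem}

In $\R^3$ there is little freedom to build such loops. A closed $2$-form is a divergence-free vector field, or magnetic field, and a characteristic curve has to follow its field lines until it meets a zero. We use fields tangent to the cylinders around an axis. On each cylinder the dynamics resembles that of a pendulum with constant torque, and its saddles move along curves of zeros issuing from the origin. For a sequence of radii $r_k\to0$, two saddles are joined by a field line that winds about $k$ times around the axis. The exponents are chosen so that $kr_k\to0$. We thus get arbitrarily short characteristic loops, and we can concatenate infinitely many of them. Together with the homoclinic loops of the saddles, these concatenations realize all the fluxes in Theorem~\ref{thm:flux}. This works for almost every $\omega$ in a large affine space. Since the conditions $h(\LL_X\omega)=0$ are linear in $\omega$, we can then choose $\omega$ according to the target $h$, and Theorem~\ref{thm:main} follows.

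The idea of filling an interval with sums of small critical values goes back to Kupka \cite{Kup65}. It was brought to end-point maps in \cite{LRT26}, and it is used with several scales at once in \cite{WZ26}. The magnetic description of abnormal curves is due to Montgomery, see \cite{Mon02}. Abnormal curves in Carnot groups were studied as concatenations of trajectories of polynomial systems in \cite{BV20}, and spiralling ones appear in \cite{Hak20}. Our determination of a form from the vanishing of its periods is in the spirit of Ilyashenko's work on Abelian integrals \cite{Ily69}, although the arguments below are elementary and do not use it.

\begin{remark}
The abnormal curves that we construct can be parametrized with bounded control. Hence Theorem~\ref{thm:main} also holds for the end-point map on $L^p$, for $1\le p\le\infty$.
\end{remark}

\begin{remark}
We do not treat odd steps, and the bound on $s$ is not optimized. We do not claim that every point of $M_{q,s}$ is abnormal, and we make no claim about length-minimizing curves.
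\end{remark}

\subsubsection*{\bf Structure of the paper}
Section~\ref{sec:prel} translates the problem into the language of closed $2$-forms. Section~\ref{sec:flux} gives two criteria for the fluxes of characteristic loops to fill a vector space. In Section~\ref{sec:family} we introduce our magnetic fields and study their homoclinic loops and spirals. Theorems~\ref{thm:flux} and~\ref{thm:main} are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Mixed coordinates in free-metabelian groups}
Let $\g$ be the Lie algebra freely generated by $V=\R^q$ among metabelian Lie algebras that are nilpotent of step at most $s$. The group $M_{q,s}$ is the associated simply connected Lie group. We have $\g=\g'\oplus V$, where $\g'=[\g,\g]$, and the map $(a,b)\mapsto\exp(a)\exp(b)$ is a diffeomorphism from $\g'\times V$ to $M_{q,s}$. We use the following formula from \cite[Section~2.5]{LLNPR26}. If $b\colon[0,1]\to V$ is absolutely continuous and $b(0)=0$, then in these coordinates
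\begin{equation}\label{eq:mixed}
\End(\dot b)=\Big(\int_0^1\rho(\ad_{b(t)})\dot b(t)\,\de t,\ b(1)\Big),\qquad \rho(z)\coloneqq\sum_{k\ge1}\frac{k}{(k+1)!}z^k.
\end{equation}

\subsection{Closed $2$-forms and abnormal curves}
For a curve $b$ as above, we write $\fl b\in\W_q^*$ for the flux of the loop obtained by following $b$ and returning to the origin along a segment.

\begin{proposition}\label{prop:model}
There is a linear identification $\g'\cong\W_q^*$ under which $\End(\dot b)=(\fl b,b(1))$. Moreover, if $b$ is characteristic for some non-zero $\omega\in\W_q$, then $\dot b$ is a critical point of $\End$.
\end{proposition}

\begin{proof}
For $\lambda\in(\g')^*$, define a polynomial $1$-form on $V$ by $A_\lambda|_b(X)\coloneqq\lambda(\rho(\ad_b)X)$. The operators $\ad_X$ commute on $\g'$. Together with the Jacobi identity, this shows that the differential of the $1$-form $X\mapsto\ad_b^kX$ is $(X,Y)\mapsto(k+1)\ad_b^{k-1}[X,Y]$. Hence
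\[
\de A_\lambda|_b(X,Y)=\lambda\big(e^{\ad_b}[X,Y]\big).
\]
The vectors $\ad_b^k[X,Y]$ span $\g'$, so the map $\lambda\mapsto\de A_\lambda\in\W_q$ is injective.

To see that it is onto, define a bracket on $V\oplus\W_q^*$, with values in $\W_q^*$, by
\[
[X,Y](\eta)=\eta|_0(X,Y),\qquad [X,h](\eta)=h(\partial_X\eta),\qquad[h,h']=0.
\]
The Jacobi identity holds because the forms $\eta$ are closed. This Lie algebra is metabelian and of step at most $s$, so the identity of $V$ extends to a morphism $\phi$ from $\g$ to it. Given $\eta\in\W_q$, the covector $\lambda(a)\coloneqq\phi(a)(\eta)$ satisfies $\de A_\lambda=\eta$, by Taylor's formula.

We have identified $\g'$ with $\W_q^*$. Since $A_\lambda$ vanishes along lines through the origin, \eqref{eq:mixed} becomes $\End(\dot b)=(\fl b,b(1))$.

Finally, let $\omega=\de A_\lambda$. The derivative of $\int_bA_\lambda$ along a variation $\delta b$, with $\delta b(0)=0$, is
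\[
A_\lambda|_{b(1)}(\delta b(1))+\int_0^1\omega(\delta b,\dot b)\,\de t.
\]
If $b$ is characteristic, the non-zero covector $(\lambda,-A_\lambda|_{b(1)})$ therefore annihilates the image of $\de\End_{\dot b}$.
\end{proof}

\begin{remark}\label{rem:GL}
The group $\mathrm{GL}_q(\R)$ acts on $M_{q,s}$ by automorphisms preserving $V$, and hence it preserves $\abn(M_{q,s},V)$. In the above coordinates the action is $T(h,b)=(Th,Tb)$, where $(Th)(\eta)=h(T^*\eta)$.
\end{remark}

\section{Fluxes of characteristic loops}\label{sec:flux}

\begin{definition}
For $\omega\in\W_q$, let $S(\omega)\subseteq\W_q^*$ be the set of fluxes of the characteristic loops of $\omega$ based at the origin.
\end{definition}

Since loops can be reversed and concatenated, $S(\omega)$ is an additive subgroup. Therefore it contains a largest vector subspace, which we denote by $E(\omega)$. A sequence of characteristic loops $b_k$ based at the origin can also be concatenated, provided that the sum of their lengths is finite. In that case $\sum_k\fl{b_k}\in S(\omega)$.

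\begin{lemma}\label{lem:arc}
Let $\varphi\colon(0,t_0)\to\W_q^*$ be a $C^1$ map with values in $S(\omega)$, such that $\varphi(t)\to0$ as $t\to0$. Then $\varphi$ takes values in $E(\omega)$.
\end{lemma}

\begin{proof}
Let $U$ be the span of the vectors $\varphi'(t)$. It contains the values of $\varphi$. Choose a basis $\varphi'(t_1),\dots,\varphi'(t_d)$ of $U$. By the inverse function theorem, the sums $\sum_i(\varphi(t_i')-\varphi(t_i))$, with $t_i'$ close to $t_i$, cover a neighborhood of $0$ in $U$. Since $S(\omega)$ is a group, it contains $U$.
\end{proof}

The second criterion is a discrete version of the first one. It is the only place where infinite concatenations occur.

\begin{lemma}\label{lem:sequence}
Let $\W^0\subseteq\W_q$ be a subspace whose annihilator is contained in $E(\omega)$, and let $\delta,\delta',C_0>0$. Let $b_k$ be characteristic loops of $\omega$, based at the origin, of length $O(k^{-\delta})$. Assume that
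\[
\fl{b_k}|_{\W^0}=\Psi(t_k),\qquad t_k\sim C_0k^{-\delta'},
\]
where $\Psi$ is a convergent Laurent series with finite polar part and with coefficients in $(\W^0)^*$. Then every $\eta\in E(\omega)^\perp$ belongs to $\W^0$ and satisfies $\Psi(t)(\eta)\equiv0$.
\end{lemma}

\begin{proof}
Let $U\subseteq(\W^0)^*$ be the span of the coefficients of $\Psi$. We show that every $y\in U$ is the restriction of an element of $S(\omega)$. Since $S(\omega)$ contains the annihilator of $\W^0$, it then contains the whole preimage of $U$ in $\W_q^*$. This preimage is a vector space, so it lies in $E(\omega)$, and the statement follows.

Since $\fl{b_k}\to0$, only positive powers occur in $\Psi$. By Gaussian elimination, there are linear coordinates on $U\cong\R^d$ in which
\[
\Psi_i(t)=t^{e_i}(1+O(t)),\qquad 0<e_1<\dots<e_d.
\]
Set $\tau_m\coloneqq t_{2^m}$ and $D_m\coloneqq\mathrm{diag}(\tau_m^{-e_1},\dots,\tau_m^{-e_d})$. As $m\to\infty$, the vectors $D_m\Psi(\tau_{m+j})$, for $0\le j<d$, converge to the columns of the invertible Vandermonde matrix $(2^{-\delta'e_ij})_{i,j}$. By rounding coordinates in these bases, we find $C$ and $m_0$ with the following property. For all $m\ge m_0$ and $y_m\in U$, there are integers $n_{m,j}$ such that
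\[
y_{m+1}\coloneqq y_m-\sum_{j=0}^{d-1}n_{m,j}\Psi(\tau_{m+j})
\]
satisfies $|D_my_{m+1}|\le C$, and $|n_{m,j}|\le C(1+|D_my_m|)$.

Start from $y_{m_0}=y$ and iterate. Then $y_m\to0$. The matrices $D_{m+1}D_m^{-1}$ are bounded, hence so are the vectors $D_my_m$ and the integers $n_{m,j}$. Concatenate the loops $b_{2^{m+j}}$, each with multiplicity $n_{m,j}$. The total length is at most a constant times $\sum_m2^{-\delta m}$, and the flux restricts to $y$ on $\W^0$.
\end{proof}

\section{A family of polynomial magnetic fields}\label{sec:family}

Throughout this section, $N=2l+2\ge48$. We let $n$ be the even number in $\{l+1,l+2\}$, and we set $\nu\coloneqq2l/n\in(1,2)$. On $\R^3$ we use Cartesian coordinates $(x,y,z)$ and cylindrical coordinates $(r,\theta,z)$. The \emph{axis} is the line $r=0$.

\subsection{Definition of the family}
Let $\OO$ be the real affine space of the polynomials
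\begin{equation}\label{eq:Omega}
\Omega(r,z)=r^{2l}-z^n+\sum_{\substack{2i+j\le N-1\\ 2i+\nu j>2l}}\Omega_{ij}\,r^{2i}z^j.
\end{equation}
Notice that $\Omega(r,0)=r^{2l}$. For constants $c\in(0,1)$ and $\varepsilon\in(0,1]$, to be fixed in Lemmas~\ref{lem:fourier} and~\ref{lem:homoclinic}, we set
\[
v(\theta)\coloneqq c+\cos N\theta,\qquad u(\theta)\coloneqq c\theta+\frac{\sin N\theta}N,\qquad f\coloneqq\int_0^z\Omega\,\de z,\qquad F\coloneqq\frac f{\varepsilon r^N}.
\]
Since $N$ is even, $r^Nv$ is a homogeneous polynomial in $(x,y)$. We consider
\begin{equation}\label{eq:omega}
\omega=\omega_\Omega\coloneqq\varepsilon r^Nv\,\de x\wedge\de y-\Omega\,r\,\de r\wedge\de z\in\W_3.
\end{equation}
This form vanishes on the axis. Away from the axis,
\[
\omega=\varepsilon r^{N+1}\de r\wedge\sigma,\qquad\sigma\coloneqq v\,\de\theta-F_z\,\de z.
\]
Hence a rectifiable curve along which $r$ and $u(\theta)-F(r,z)$ are constant is characteristic.

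Put $r=t^n$. After the substitution $z=t^{2l}\hat z$, the polynomial $r^{-2l}\Omega$ becomes $1-\hat z^n+O(t)$. Thus, for small $r>0$, the polynomial $\Omega(r,\cdot)$ has two simple roots
\[
\zeta_\pm(r)=\pm r^\nu(1+O(t)),
\]
and it is positive between them. These roots are convergent power series in $t$, whose coefficients are polynomials in the $\Omega_{ij}$ with rational coefficients. The function $F(r,\cdot)$ has a local minimum at $\zeta_-$ and a local maximum at $\zeta_+$.

The function $v$ has $2N$ simple zeros in $[0,2\pi)$. We split them into the set $P_-$ of local minima of $u$ and the set $P_+$ of local maxima, and we put $P\coloneqq P_-\cup P_+$. For $p\in P_\pm$ we write $\zeta_p\coloneqq\zeta_\pm$ and
\[
C_p(r)\coloneqq(r,p,\zeta_p(r)).
\]
The curves $C_p$ issue from the origin, and their length up to radius $r$ is $O(r)$. Both $\sigma$ and $\omega$ vanish at their points, so they are characteristic.

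\subsection{A generic member of the family}

\begin{lemma}\label{lem:generic}
There is $\Omega_*\in\OO$ such that the following hold for $\Omega=\Omega_*$.
\begin{enumerate}[(i)]
\item The coefficient of $z^{N-1}$ is non-zero, and $\Omega(r,\cdot)$ has $N-1$ distinct complex roots for small $r>0$.
\item The polynomial $f(0,\cdot)$ has at least three distinct complex critical values.
\item There is a point with $r\ne0$ at which $\Omega=\Omega_z=0$ and $\Omega_{zz}\ne0$.
\item If a real polynomial $Q$ satisfies $Q(r,\zeta_-(r),\zeta_+(r))=0$ for small $r>0$, then $Q(r,\zeta,\zeta')=0$ whenever $r\ne0$ and $\zeta,\zeta'$ are distinct complex roots of $\Omega(r,\cdot)$.
\end{enumerate}
In particular, a real polynomial in $(r,z)$ that vanishes on one of the branches $z=\zeta_\pm(r)$ is divisible by $\Omega_*$.
\end{lemma}

\begin{proof}
Conditions (i) and (ii) together define a Zariski open subset of $\OO$. It contains $r^{2l}-z^n+z^{N-1}$. Indeed, (i) is clear for this polynomial. The critical values in (ii) are $0$ and $(\frac1N-\frac1{n+1})\zeta^{n+1}$, with $\zeta^{N-1-n}=1$, and $N-1-n$ does not divide $n+1$.

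Using the coefficients of $r^2z^n$, $z^{n+1}$, $z^{n+2}$, and $z^{n+3}$, we can arrange that $\Omega=\Omega_z=0$ and $\Omega_r=\Omega_{zz}=1$ at $(1,1)$. By the implicit function theorem, (iii) holds on a non-empty open subset of $\OO$. We may therefore choose $\Omega_*$ satisfying (i)--(iii) whose coefficients $\Omega_{ij}$ are algebraically independent over $\mathbb Q$. Let $\mathbb K$ be the field that they generate.

We prove (iv). The series $\zeta_\pm$ lie in $\mathbb K[[t]]$. Expanding the coefficients of $Q$ in a $\mathbb K$-basis of their span, and clearing denominators, we may assume that $Q=\widetilde Q(r,z,z',\Omega_*)$ for a polynomial $\widetilde Q$ with rational coefficients. The Taylor coefficients in $t$ of $\widetilde Q(t^n,\zeta_-,\zeta_+,\Omega)$ are rational polynomials in the $\Omega_{ij}$. They vanish at $\Omega_*$, hence identically. It follows that $\widetilde Q$ vanishes on a non-empty open subset of
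\[
\mathcal Z\coloneqq\big\{(r,z,z',\Omega)\in\C^3\times\OO_\C:\ rzz'(z-z')\ne0,\ \Omega(r,z)=\Omega(r,z')=0\big\},
\]
where $\OO_\C$ is the complexification of $\OO$. Here we used that $(r,\Omega)$ are local coordinates on $\mathcal Z$ near a pair of simple roots. The two equations defining $\mathcal Z$ can be solved uniquely for $\Omega_{0,n+1}$ and $\Omega_{0,n+2}$, so $\mathcal Z$ is a connected complex manifold. Thus $\widetilde Q$ vanishes on $\mathcal Z$. Since $\Omega(r,0)\neq0$ for $r\ne0$, this gives (iv).

For the last assertion, divide by $\Omega_*$ with respect to $z$. By (i) and (iv), the remainder has $N-1$ roots for each small $r>0$, so it is zero.
\end{proof}

\subsection{Homoclinic loops}
For $p\in P$, let $p'\in\R$ be the nearest point with $u(p')=u(p)$, taken strictly to the left of $p$ if $p\in P_-$, and strictly to the right if $p\in P_+$. Let $I_p$ be the closed interval between $p$ and $p'$, and define on it $w_p\coloneqq|u-u(p)|^{1/2}$. For a trigonometric polynomial $g$ we set
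\[
\mm_k(g)\coloneqq\Big(\int_{I_p}g\,w_p^k\,\de\theta\Big)_{p\in P}\in\R^{2N}.
\]

\begin{lemma}\label{lem:fourier}
If $c>0$ is sufficiently small, then the following hold.
\begin{enumerate}[(a)]
\item If $\deg(g)\le N$ and $\mm_1(g)=0$, then $g$ is a multiple of $v$.
\item If $\deg(g)\le N+1$, only odd frequencies occur in $g$, and $\mm_1(g)=\mm_3(g)=0$, then $g=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mm_1(v)=0$, because $v=\pm(w_p^2)'$ and $w_p$ vanishes at both ends of $I_p$. Thus both statements are lower bounds on the rank of a linear map, and it suffices to prove them for the limits of $\mm_1$ and $\mm_3$ as $c\to0$.

Let $W(\theta)=\cos(N\theta/2)$ for $|\theta|\le\pi/N$, and $W=0$ elsewhere. Up to a constant factor, the weights $w_p$ converge to the translates of $W$ centered at the $2N$ zeros of $\cos N\theta$. Hence, in the limit, $\mm_k(g)=0$ means that $g*W^k$ is divisible by $\cos N\theta$. Convolution with $W^k$ multiplies the $m$-th Fourier coefficient by $\mu_k(m)\coloneqq\int W^k\cos(m\theta)\,\de\theta$. For $|m|\le N+1$ we have
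\[
\mu_1(m)=\frac{4N\cos(\pi m/N)}{N^2-4m^2}>0,\qquad\frac{\mu_3(m)}{\mu_1(m)}=\frac{6N^2}{9N^2-4m^2}.
\]
The first expression is extended by continuity at $|m|=N/2$. The second one follows from $(W^3)''=\frac{N^2}4(6W-9W^3)$.

In case (a), $g*W$ is a constant multiple of $\cos N\theta$, and hence so is $g$. In case (b), there are $a,a'\in\C$ with
\[
g*W=\cos(N\theta)\,\mathrm{Re}(ae^{i\theta}),\qquad g*W^3=\cos(N\theta)\,\mathrm{Re}(a'e^{i\theta}).
\]
We get $a'=a\,\mu_3(m)/\mu_1(m)$ both for $m=N+1$ and for $m=1-N$. The two ratios differ, so $a=0$ and $g=0$.
\end{proof}

We fix such a value of $c$. For $p\in P$ and small $r$, let $\xi\mapsto Z(\xi)$ be the increasing Morse parametrization defined by
\[
Z(0)=\zeta_p(r),\qquad|f(r,Z(\xi))-f(r,\zeta_p(r))|=\xi^2.
\]
By the rescaling $z=r^\nu\hat z$, it is analytic for $|\xi|$ up to a constant times $r^{l+\nu/2}$. Since $\nu<2$, this range is much larger than $r^{N/2}$. Hence, for $0<r<r_0$, the two graphs
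\[
z=Z\big(\pm\sqrt{\varepsilon r^N}\,w_p(\theta)\big),\qquad\theta\in I_p,
\]
are defined on the cylinder of radius $r$. Here $r_0$ can be chosen uniformly for $\varepsilon\le1$ and for $\Omega$ in a bounded set. The graphs form a rectifiable loop through $C_p(r)$, on which $u-F$ is constant. We join it to the origin along $C_p$, and we call the resulting characteristic loop \emph{homoclinic}.

The restriction of $\eta\in\W_3$ to a cylinder is $R_\eta\,\de\theta\wedge\de z$, where $R_\eta\coloneqq\eta(\partial_\theta,\partial_z)$. The function $R_\eta$ belongs to the space $\mathcal R$ of polynomials in $(x,y,z)$ of degree at most $N+1$ that vanish on the axis. Up to a non-zero factor, the flux of a homoclinic loop on $\eta$ is $(J_\varepsilon R_\eta)_p(r)$, where
\begin{equation}\label{eq:J}
(J_\varepsilon R)_p(r)\coloneqq\frac1{2Z'(0)\sqrt{\varepsilon r^N}}\int_{I_p}\int_{|\xi|\le\sqrt{\varepsilon r^N}w_p(\theta)}R(r,\theta,Z(\xi))\,Z'(\xi)\,\de\xi\,\de\theta.
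\end{equation}
This expression is analytic in $(r,\Omega)$. We regard $J_\varepsilon$ as a linear map from $\mathcal R$ to the space of $\R^{2N}$-valued functions on $(0,r_0)$. By analyticity, its kernel does not depend on $r_0$.

Consider the vector field $B\coloneqq\Omega\,\partial_\theta+\varepsilon r^Nv\,\partial_z$. On the universal cover of a cylinder, every smooth function $Q$ satisfies
\begin{equation}\label{eq:BQ}
\de(\varepsilon r^NQ\,\sigma)=-(BQ)\,\de\theta\wedge\de z.
\end{equation}
Since $\sigma$ vanishes along the homoclinic loops, $\ker(J_\varepsilon)$ contains
\[
\mathcal N\coloneqq B\big(\spn\{x,\ y,\ x^2-y^2,\ xy,\ xz,\ yz,\ z,\ z^2,\ r^2\theta\}\big)\subseteq\mathcal R.
\]
This space has dimension $9$. Indeed, if $Q$ is in the above span and $BQ=0$, then comparing degrees in $z$ gives $Q_\theta=Q_z=0$, and so $Q=0$. From \eqref{eq:BQ} and Cartan's formula we also get
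\begin{equation}\label{eq:RLie}
R_{\LL_X\omega}=-\tfrac12B(Xr^2),\qquad\text{for every affine vector field $X$.}
\end{equation}

\begin{lemma}\label{lem:homoclinic}
There is $\varepsilon\in(0,1]$ such that $\ker(J_\varepsilon)=\mathcal N$ for all $\Omega$ in an open subset of $\OO$ of full measure.
\end{lemma}

\begin{proof}
It suffices to find $\varepsilon$ that works for $\Omega=\Omega_*$. Indeed, on each open ball of $\OO$ containing $\Omega_*$, the desired equality then follows from the non-vanishing of a minor built from finitely many of the functionals \eqref{eq:J}. This minor is analytic in $\Omega$, and it can be chosen non-zero at $\Omega_*$.

So let $\Omega=\Omega_*$. Expanding the inner integral in \eqref{eq:J}, we get $J_\varepsilon=J^0+\varepsilon J^1+O(\varepsilon^2)$ for each fixed $r$, where
\begin{align*}
(J^0R)_p&=\int_{I_p}R(r,\theta,\zeta_p)\,w_p\,\de\theta,\\
(J^1R)_p&=\frac{r^N}{6Z'(0)}\int_{I_p}\partial_\xi^2\big|_{\xi=0}\big(R(r,\theta,Z)Z'\big)\,w_p^3\,\de\theta.
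\end{align*}

\medskip
\paragraph{\textbf{Step 1: The kernel of $J^0$}}
Let $J^0R=0$. Divide with respect to $z$, writing $R=\Omega R_1+R_2$ with $\deg_z(R_2)<N-1$. Since $\Omega$ has total degree $N-1$, we have $\deg(R_1)\le2$ and $\deg(R_2)\le N+1$. For each $p$, the polynomial $\int_{I_p}R_2(r,\theta,z)w_p\,\de\theta$ vanishes on the branch $z=\zeta_p(r)$. By Lemma~\ref{lem:generic} it is divisible by $\Omega$, hence it is zero. Therefore, in the expansion
\[
R_2=\sum_{j+m\le N+1}z^jr^mg_{j,m}(\theta),\qquad\deg(g_{j,m})\le m,
\]
we have $\mm_1(g_{j,m})=0$ for all $j,m$. By Lemma~\ref{lem:fourier}(a),
\begin{equation}\label{eq:kerJ0}
R=\Omega R_1+(\kappa_0+\kappa_1z)r^Nv+K,
\end{equation}
where $\kappa_0,\kappa_1\in\R$ and $K$ belongs to the space $\mathcal K$ of homogeneous polynomials of degree $N+1$ in $(x,y)$. Since $R$ vanishes on the axis, so does $R_1$, which thus ranges in a space of dimension $7$. The polynomials \eqref{eq:kerJ0} with $K=0$ form a $9$-dimensional space $\mathcal N_0$, and $\mathcal N_0\cap\mathcal K=\{0\}$. Fix a complement $\mathcal C$ of $\mathcal N_0$ in $\mathcal R$ that contains $\mathcal K$. We have proved that $\mathcal C\cap\ker(J^0)\subseteq\mathcal K$.

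\medskip
\paragraph{\textbf{Step 2: The second term of the expansion}}
Suppose that $\dim\ker(J_\varepsilon)>9$ for all $\varepsilon\in(0,1]$. Then there are unit vectors $R^\varepsilon\in\mathcal C\cap\ker(J_\varepsilon)$. Along a sequence $\varepsilon\to0$, they converge to a non-zero $K=r^{N+1}g(\theta)\in\mathcal K$ with $J^0K=0$. Thus $\mm_1(g)=0$, and by Lemma~\ref{lem:fourier}(b) there is $p\in P$ with $\mm_3(g)_p\ne0$.

Along the same sequence, $-\varepsilon^{-1}J^0R^\varepsilon\to J^1K$ pointwise. The image of $J^0$ is finite-dimensional, so it contains $J^1K$. In particular, $(J^1K)_p(r)=Q(r,\zeta_p(r))$ for a polynomial $Q$. On the other hand, inverting the Taylor series that defines $Z$, we find
\[
(J^1K)_p=\mm_3(g)_p\,r^{2N+1}\frac{Z'''(0)}{6Z'(0)}=\pm\,\mm_3(g)_p\,r^{2N+1}\,\frac{5\Omega_{zz}^2-3\Omega_z\Omega_{zzz}}{36\,\Omega_z^3}\bigg|_{z=\zeta_p(r)}.
\]
By Lemma~\ref{lem:generic}, the polynomial
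\[
\pm\,\mm_3(g)_p\,r^{2N+1}(5\Omega_{zz}^2-3\Omega_z\Omega_{zzz})-36\,Q\,\Omega_z^3
\]
is divisible by $\Omega$. But it does not vanish at the point given by Lemma~\ref{lem:generic}(iii), a contradiction.
\end{proof}

From now on $\varepsilon$ is fixed as in Lemma~\ref{lem:homoclinic}. We describe the space
\[
\W^0\coloneqq\{\eta\in\W_3:R_\eta\in\mathcal N\}.
\]
A \emph{datum} is a tuple $(G,\beta,\alpha_0,\alpha_1,\alpha_2)$, where $\alpha_i\in\R$, $\beta\in\spn\{r^2,r^4,\dots,r^N\}$, and $G$ is a polynomial in $(x,y,z)$ of degree at most $N$ whose Fourier expansion in $\theta$ has no $\cos N\theta$ term. With a datum we associate the polynomial $1$-form
\begin{equation}\label{eq:A}
A=G\,r\,\de r+(\beta+\alpha_0r^{N+2}F)\,\de\theta+(\alpha_1z+\alpha_2z^2)\big(r^Nv\,\de\theta+r^{N-1}\sin N\theta\,\de r\big).
\end{equation}
The last factor is polynomial because it equals $cr^N\de\theta+\de(r^N\sin N\theta)/N$. The coefficients of $A$ have degree at most $N+1$.

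\begin{lemma}\label{lem:normal}
Every $\eta\in\W^0$ is of the form $\LL_X\omega+\de A$, with $X$ affine and $A$ as in \eqref{eq:A}.
\end{lemma}

\begin{proof}
By \eqref{eq:RLie}, Lie derivatives account for the first six generators of $\mathcal N$. The remaining three are obtained by choosing the $\alpha_i$, since
\[
R_{\de A}=-\varepsilon^{-1}\alpha_0r^2\Omega-(\alpha_1+2\alpha_2z)r^Nv.
\]
So we may assume that $R_\eta=0$. Then $\eta=\chi_1\,\de x\wedge\de y-\chi_2\,r\,\de r\wedge\de z$, for polynomials $\chi_1,\chi_2$ of degree at most $N$ and $N-1$, respectively. Subtracting the differential of $(\int_0^z\chi_2\,\de z)\,r\,\de r$, we reduce to $\chi_2=0$. Then $\chi_1$ does not depend on $z$, because $\eta$ is closed. Splitting off its average in $\theta$, we write $\chi_1=\beta'(r)/r-G_\theta$, so that $\eta=\de(G\,r\,\de r+\beta\,\de\theta)$.

At this point $\beta$ may contain a term $r^{N+2}$, and $G$ a term $r^N\cos N\theta$. The first is removed by subtracting a multiple of $\iota_{r\partial_r}\omega=\varepsilon r^{N+2}v\,\de\theta-r^2\Omega\,\de z$. Indeed, up to an exact form this equals $\varepsilon cr^{N+2}\de\theta+\widetilde G\,r\,\de r$, with $\deg(\widetilde G)\le N$. The second is then removed by means of $\iota_{\partial_\theta}\omega=-\varepsilon r^Nv\,r\,\de r$.
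\end{proof}

\subsection{Spiralling saddle connections}\label{sec:spirals}
Fix $p_-\in P_-$ and $p_+\in P_+$. We have
\[
F(r,\zeta_+(r))-F(r,\zeta_-(r))=\frac{2n}{(n+1)\varepsilon}\,r^{\nu-2}(1+O(t)),
\]
which tends to infinity as $r\to0$. Hence, for all large integers $k$, there are radii $r_k\sim C_1k^{-1/(2-\nu)}$, with $C_1>0$, such that
\begin{equation}\label{eq:quantization}
F(r_k,\zeta_+(r_k))-F(r_k,\zeta_-(r_k))=u(p_++2\pi k)-u(p_-).
\end{equation}
Since $c>0$, the values of $u$ at its successive local minima increase, and so do the values at its local maxima. Thus $u$ maps $[p_-,p_++2\pi k]$ onto $[u(p_-),u(p_++2\pi k)]$. Moreover, $F(r_k,\cdot)$ is increasing on $[\zeta_-,\zeta_+]$. By \eqref{eq:quantization}, the equation
\[
F(r_k,z)-F(r_k,\zeta_-(r_k))=u(\theta)-u(p_-),\qquad z\in[\zeta_-(r_k),\zeta_+(r_k)],
\]
defines $z$ as a continuous function of $\theta\in[p_-,p_++2\pi k]$. Its graph on the cylinder of radius $r_k$ is a characteristic curve from $C_{p_-}(r_k)$ to $C_{p_+}(r_k)$, which we call the $k$-th \emph{spiral}.

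Let $b_k$ be the loop that leaves the origin along $C_{p_-}$, follows the $k$-th spiral, and returns along $C_{p_+}$. The height along the spiral has $O(k)$ intervals of monotonicity. Therefore
\begin{equation}\label{eq:length}
\mathrm{length}(b_k)=O(kr_k+kr_k^\nu)=O\big(k^{-(\nu-1)/(2-\nu)}\big).
\end{equation}
This tends to zero because $\nu>1$.

The flux of $b_k$ on $\W^0$ can be computed exactly. Given a datum, set $\Theta\coloneqq c^{-1}(F-N^{-1}\sin N\theta)$ and
\begin{align*}
\Phi&\coloneqq\beta\,\Theta+\alpha_0r^{N+2}\Big(\frac c2\Theta^2-\frac{\cos N\theta}{N^2}\Big)+\frac1\varepsilon\int_0^z(\alpha_1z+\alpha_2z^2)\,\Omega\,\de z,\\
\Gamma&\coloneqq rG+(\alpha_1z+\alpha_2z^2)\,r^{N-1}\sin N\theta-\partial_r\Phi.
\end{align*}
Both $\Phi$ and $\Gamma$ are polynomials in $r^{\pm1}$, $z$, $\cos\theta$, and $\sin\theta$. Since $\sigma=c(\de\theta-\de\Theta)$ modulo $\de r$, a direct computation gives
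\begin{equation}\label{eq:primitive}
A=\de\Phi+\Gamma\,\de r+\Big(\frac\beta c+\alpha_0r^{N+2}\Theta+(\alpha_1z+\alpha_2z^2)r^N\Big)\sigma.
\end{equation}
The forms $\de r$ and $\sigma$ vanish along the spirals. Consequently, $\fl{b_k}(\de A)=\Psi_A(r_k)$, where
\[
\Psi_A(r)\coloneqq\int_{C_{p_-}|_{[0,r]}}A-\int_{C_{p_+}|_{[0,r]}}A+\Phi(C_{p_+}(r))-\Phi(C_{p_-}(r)).
\]
The function $\Psi_A$ does not depend on $k$. It is a convergent Laurent series in $t=r^{1/n}$ with finite polar part, and it depends linearly on the datum. Since $\sigma$ also vanishes along $C_{p_\pm}$, from \eqref{eq:primitive} we get
\begin{equation}\label{eq:Psi}
\frac{\de\Psi_A}{\de r}=\Gamma(r,p_-,\zeta_-(r))-\Gamma(r,p_+,\zeta_+(r)).
\end{equation}

\begin{lemma}\label{lem:spirals}
For all $\Omega$ in a non-empty Zariski open subset of $\OO$, the following holds. If \eqref{eq:Psi} vanishes identically for all $(p_-,p_+)\in P_-\times P_+$, then $\de A=\LL_X\omega$ for an affine vector field $X$.
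\end{lemma}

\begin{proof}
Call a datum \emph{trivial} if $\beta=0$, all $\alpha_i$ vanish, and $G=\Omega G_1+G_2(r^2)$, with $G_1$ affine and $G_2$ a polynomial. For such a datum \eqref{eq:Psi} vanishes, and $\de A=\LL_{G_1\partial_z}\omega$. The trivial data form a vector space whose dimension does not depend on $\Omega$. The vanishing of the Laurent coefficients of \eqref{eq:Psi} is a linear system on the datum, which depends polynomially on $\Omega$. So it suffices to show that, for $\Omega=\Omega_*$, all its solutions are trivial.

Consider a solution, and let $r>0$ be small. By Lemma~\ref{lem:generic}(iv), we have $\Gamma(r,p_-,\zeta)=\Gamma(r,p_+,\zeta')$ for all $p_\pm\in P_\pm$ and all distinct complex roots $\zeta,\zeta'$ of $\Omega(r,\cdot)$. As there are at least three roots, there is a number $\kappa(r)$ such that
\begin{equation}\label{eq:constant}
\Gamma(r,p,\zeta)=\kappa(r),\qquad\text{for every $p\in P$ and every root $\zeta$ of $\Omega(r,\cdot)$.}
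\end{equation}

We first examine the poles at $r=0$. The polar part of $\Phi$ is that of
\[
\frac{\beta f}{c\varepsilon r^N}+\frac{\alpha_0f^2}{2c\varepsilon^2r^{N-2}}.
\]
Suppose that $\alpha_0\ne0$, or that $\beta$ is not a multiple of $r^N$. Then, for some $m>0$ and some constants $(\kappa_1,\kappa_2)\ne(0,0)$,
\[
r^m\Gamma=\kappa_1f(0,z)+\kappa_2f(0,z)^2+O(r),
\]
locally uniformly in $z\in\C$. As $r\to0$, the roots of $\Omega(r,\cdot)$ converge to the critical points of $f(0,\cdot)$. By \eqref{eq:constant}, a non-constant polynomial of degree at most two takes the same value at all critical values of $f(0,\cdot)$. This contradicts Lemma~\ref{lem:generic}(ii).

Hence $\alpha_0=0$ and $\beta=\beta_Nr^N$. It follows that
\[
\Gamma=rG+\big(c^{-1}\beta_N+\alpha_1z+\alpha_2z^2\big)r^{N-1}\sin N\theta+(\text{terms independent of $\theta$}).
\]
For each root $\zeta$, the trigonometric polynomial $\Gamma(r,\cdot,\zeta)-\kappa(r)$ has degree at most $N$ and vanishes at the $2N$ zeros of $v$. So it is a constant multiple of $v$. Having no $\cos N\theta$ term, it is zero. The $\sin N\theta$ term of $G$ is $g_Nr^N\sin N\theta$ for a constant $g_N$, so
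\[
g_Nr^2+c^{-1}\beta_N+\alpha_1\zeta+\alpha_2\zeta^2=0
\]
for all roots $\zeta$ and all small $r>0$. This forces $\alpha_1=\alpha_2=\beta_N=g_N=0$.

We are left with $\Gamma=rG$, and $G(r,\theta,\zeta)=\kappa(r)/r$ for all $\theta$ and all roots $\zeta$. Divide $G$ by $\Omega$ with respect to $z$. The quotient has degree at most one. The remainder has degree less than $N-1$ in $z$ and equals $\kappa(r)/r$ at $N-1$ distinct points, so it depends only on $r$. Thus the datum is trivial.
\end{proof}

\subsection{Affine symmetries}

\begin{lemma}\label{lem:symmetries}
Let $\Pi$ be a polynomial in $(r^2,z)$ of positive degree in $z$, let $\epsilon\in\{0,\varepsilon\}$, and set $\eta\coloneqq\epsilon r^Nv\,\de x\wedge\de y-\Pi\,r\,\de r\wedge\de z$. Let $X$ be an affine vector field on $\R^3$ with $\LL_X\eta=0$.
\begin{enumerate}[(a)]
\item If $\epsilon\ne0$, then $X=0$.
\item If $\epsilon=0$ and $\Pi=z^j+r^2z^{j-2}$, with $j\ge3$, then $X\in\R\partial_\theta$.
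\end{enumerate}
\end{lemma}

\begin{proof}
As in \eqref{eq:RLie}, the polynomial $Q\coloneqq Xr^2$ satisfies $\Pi Q_\theta+\epsilon r^NvQ_z=0$. It has degree at most two and vanishes on the axis, so $Q_z$ does not depend on $z$. Hence $Q_\theta=0$, and $Q$ is a multiple of $r^2$. This means that $X=a\,r\partial_r+a'\partial_\theta+g\,\partial_z$, with $a,a'\in\R$ and $g$ affine. The equation $\LL_X\eta=0$ now reads
\[
\epsilon r^N\big((N+2)av+a'v'\big)=\Pi g_\theta,\qquad a(r\Pi_r+2\Pi)+(g\Pi)_z=0.
\]
Comparing degrees in $z$, both sides of the first equation vanish, and $g=g_0+g_1z$. In case (a) we get $a=a'=0$, and then $g=0$. In case (b) the second equation gives $g_0=0$ and $2a+(j+1)g_1=4a+(j-1)g_1=0$, whence $a=g_1=0$.
\end{proof}

\section{Main results}\label{sec:main}

Let $\OO'\subseteq\OO$ be an open set of full measure on which the conclusions of Lemmas~\ref{lem:homoclinic} and~\ref{lem:spirals} hold and the coefficient of $z^{N-1}$ is non-zero.

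\subsection{Proof of Theorem~\ref{thm:flux}}
We prove that, for every $\Omega\in\OO'$, the form $\omega=\omega_\Omega$ satisfies
\begin{equation}\label{eq:E3}
E(\omega)^\perp=\{\LL_X\omega:\ X\text{ is an affine vector field on }\R^3\}.
\end{equation}
This implies the theorem, because $E(\omega)\subseteq S(\omega)$ and $S(\omega)$ annihilates the right-hand side. For the same reason, only the inclusion $\subseteq$ needs proof.

By Lemma~\ref{lem:arc}, the fluxes of the homoclinic loops lie in $E(\omega)$. By Lemma~\ref{lem:homoclinic}, they span the annihilator of $\W^0$. Choose the decomposition $\eta=\LL_X\omega+\de A$ of Lemma~\ref{lem:normal} linearly in $\eta\in\W^0$. For each pair $(p_-,p_+)$, the loops $b_k$ of Section~\ref{sec:spirals} satisfy $\fl{b_k}(\eta)=\Psi_A(r_k)$. In view of \eqref{eq:length}, Lemma~\ref{lem:sequence} applies with $t_k=r_k^{1/n}$. Thus, if $\eta\in E(\omega)^\perp$, then $\eta\in\W^0$ and $\Psi_A\equiv0$ for all pairs $(p_-,p_+)$. By Lemma~\ref{lem:spirals}, the form $\de A$ is a Lie derivative of $\omega$ along an affine field, and hence so is $\eta$. \qed

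\subsection{Passing to higher rank}
Let $q\ge3$. Write the points of $\R^q$ as $(\mathbf x,\tau)\in\R^3\times\R^{q-3}$, and let $\pi$ be the projection onto $\R^3$. A curve is characteristic for $\pi^*\omega$ exactly when its projection is characteristic for $\omega$. Denote by $\aff$ the space of affine vector fields on $\R^q$ with values in $\R^3\times\{0\}$. It has dimension $3(q+1)$.

\begin{proposition}\label{prop:rankq}
Let $\Omega\in\OO'$. If $h\in\W_q^*$ satisfies $h(\LL_X\pi^*\omega_\Omega)=0$ for all $X\in\aff$, then $h\in S(\pi^*\omega_\Omega)$.
\end{proposition}

\begin{proof}
Write $\omega=\omega_\Omega$ and let $\eta\in E(\pi^*\omega)^\perp$. It suffices to prove that $\eta=\LL_X\pi^*\omega$ for some $X\in\aff$.

Any characteristic loop of $\omega$ can be placed in the slice $\R^3\times\{\tau\}$ and joined to the origin by a segment in $\{0\}\times\R^{q-3}$. This maps $E(\omega)$ linearly into $E(\pi^*\omega)$. Hence the restriction $\eta_\tau$ of $\eta$ to the slice lies in $E(\omega)^\perp$. Expanding in monomials of $\tau$ and using \eqref{eq:E3}, we get
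\[
\eta_\tau=\sum_\alpha\tau^\alpha\LL_{X_\alpha}\omega,\qquad\deg(\LL_{X_\alpha}\omega)\le N-|\alpha|,
\]
with $X_\alpha$ affine. Apply Lemma~\ref{lem:symmetries}(a) to the homogeneous part of $\omega$ of degree $N$. It shows that $\LL_{X_\alpha}\omega$ has degree $N$ if $X_\alpha$ is not constant, and degree $N-1$ if $X_\alpha$ is a non-zero constant. Therefore $X\coloneqq\sum_\alpha\tau^\alpha X_\alpha$ belongs to $\aff$. The form $\LL_X\pi^*\omega$ is annihilated by $S(\pi^*\omega)$. Subtracting it, we may assume that $\eta_\tau=0$ for every $\tau$. Then $\eta$ has a polynomial primitive of the form $\sum_jG_j(\mathbf x,\tau)\,\de\tau_j$, and we must show that $\eta=0$.

Let $\mathbf x$ be a point on a spiral, and join the origin of $\R^3$ to $\mathbf x$ by a characteristic curve. Consider the boundary of the product of this curve with the segment $[\tau,\tau+te_j]$, joined to the origin as before. By Lemma~\ref{lem:arc}, the flux of this loop lies in $E(\pi^*\omega)$. Evaluating it on $\eta$ and differentiating at $t=0$, we get $G_j(\mathbf x,\tau)=G_j(0,\tau)$.

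Since $u(\theta+2\pi)=u(\theta)+2\pi c$, the $k$-th spiral meets each vertical line of the cylinder $r=r_k$ in at least $k-1$ distinct points. So a polynomial vanishing on all spirals vanishes on infinitely many cylinders, and it is zero. Hence the $G_j$ depend only on $\tau$. Finally, all loops in $\{0\}\times\R^{q-3}$ are characteristic, and their fluxes lie in $E(\pi^*\omega)$, by Lemma~\ref{lem:arc} applied to their dilations. We conclude that $\eta=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We have $N=s-2=2l+2$, with $l\ge6q+5$. Let $e_3\in\R^q$ be the unit vector of the axis. The segment from $0$ to $e_3$ is characteristic for every $\pi^*\omega_\Omega$. Appending it to a characteristic loop, from Propositions~\ref{prop:model} and~\ref{prop:rankq} we get
\begin{equation}\label{eq:criterion}
(h,e_3)\in\abn(M_{q,s},V)\quad\text{if there is $\Omega\in\OO'$ with $h(\LL_X\pi^*\omega_\Omega)=0$ for all $X\in\aff$.}
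\end{equation}
Fix a basis $\partial_\theta,X_1,\dots,X_D$ of $\aff$, where $D=3q+2$. The form
\[
\eta_0\coloneqq\LL_{\partial_\theta}\pi^*\omega_\Omega=-\varepsilon Nr^N\sin N\theta\,\de x\wedge\de y
\]
does not depend on $\Omega$. Let $H\subseteq\W_q^*$ be the hyperplane that annihilates it. For $h\in H$, consider the affine map
\[
\Lambda_h\colon\OO\to\R^D,\qquad\Omega\mapsto\big(h(\LL_{X_i}\pi^*\omega_\Omega)\big)_{i=1,\dots,D}.
\]

\medskip
\paragraph{\textbf{Step 1: The map $\Lambda_h$ is onto for generic $h$}}
For $m=1,\dots,D$, set $j_m\coloneqq n+2m-1$ and $\Pi_m\coloneqq z^{j_m}+r^2z^{j_m-2}$. If $l$ is odd, then $n=l+1$ and $l\ge6q+5$. If $l$ is even, then $n=l+2$ and $l\ge6q+6$. In both cases $j_D=n+6q+3\le2l-1$. Moreover, $\nu j_m>2l$ and $2+\nu(j_m-2)\ge2l+2-\nu>2l$. By \eqref{eq:Omega}, each $\Pi_m$ is a direction of the affine space $\OO$. The corresponding variation of $\pi^*\omega_\Omega$ is $\eta_m\coloneqq-\pi^*(\Pi_m\,r\,\de r\wedge\de z)$.

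If $X\in\aff$ and $\LL_X\eta_m=0$, then $X$ is a multiple of $\partial_\theta$ on each slice, by Lemma~\ref{lem:symmetries}(b). Being affine, $X$ lies in $\R\partial_\theta$. So, for fixed $m$, the forms $\LL_{X_i}\eta_m$ are linearly independent. They only have homogeneous components of degrees $j_m$ and $j_m+1$. These pairs of degrees are disjoint for different $m$, and they are smaller than $N$, which is the degree of $\eta_0$. Hence $\eta_0$ and the $D^2$ forms $\LL_{X_i}\eta_m$ are linearly independent. In particular, there is $h\in H$ with $h(\LL_{X_i}\eta_m)=\delta_{im}$. Therefore the set $H'$ of those $h\in H$ for which $\Lambda_h$ is onto is a non-empty Zariski open subset of $H$.

\medskip
\paragraph{\textbf{Step 2: Finding a solution in $\OO'$}}
Consider
\[
\mathcal I\coloneqq\{(h,\Omega)\in H\times\OO:\Lambda_h(\Omega)=0\}.
\]
By Lemma~\ref{lem:symmetries}(a), applied on each slice, the map $X\mapsto\LL_X\pi^*\omega_\Omega$ is injective on $\aff$ for every $\Omega\in\OO$. Hence $\mathcal I$ is a vector bundle over $\OO$. Its part over $\OO'$ is thus open and of full measure in $\mathcal I$. On the other hand, the open subset $\mathcal I\cap(H'\times\OO)$ is an affine bundle over $H'$. By Fubini's theorem, the projection $H''$ of $\mathcal I\cap(H'\times\OO')$ to $H'$ has full measure in $H$, and it is open. By \eqref{eq:criterion}, the set $H''\times\{e_3\}$ is contained in $\abn(M_{q,s},V)$.

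\medskip
\paragraph{\textbf{Step 3: Using the linear automorphisms}}
Let $T_\phi\in\mathrm{GL}_q(\R)$ be the rotation by the angle $\phi$ in the $(x,y)$-plane, and consider the smooth map
\[
\Xi\colon\R\times H\to\W_q^*,\qquad(\phi,h)\mapsto T_\phi h,
\]
between manifolds of the same dimension. It is onto. Indeed, $T_{\pi/N}^*\eta_0=-\eta_0$, so the orbit of every functional under these rotations meets $H$. Let $U$ be the image of the set of regular points of $\Xi$ that lie in $\R\times H''$. Then $U$ is open. Its complement is covered by the critical values of $\Xi$ and by the image of the null set $\R\times(H\setminus H'')$. By the finite-dimensional Sard theorem, $U$ has full measure.

The rotations fix $e_3$. By Remark~\ref{rem:GL}, the abnormal set contains $U\times\{e_3\}$, and hence it contains
\[
\mathcal U\coloneqq\{(Th,Te_3):\ T\in\mathrm{GL}_q(\R),\ h\in U\}.
\]
The set $\mathcal U$ is open, because $(T,h)\mapsto(Th,Te_3)$ is a submersion. For every $b\ne0$, it meets $\W_q^*\times\{b\}$ in a subset of full measure. Thus $\mathcal U$ has full measure in $M_{q,s}$. \qed

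\end{document}
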